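\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Brownian motion in an ideal gas via clean collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a hard ball that collides elastically with an infinite ideal gas in thermal equilibrium, in dimension $d\geq3$. If the ball is at least $400$ times as heavy as a gas particle, we prove that its position converges under diffusive rescaling to a nondegenerate Brownian motion. The mass, radius, density and temperature are all held fixed, and the last three are arbitrary. We also show that the diffusion constant tends to Einstein's value as the mass tends to infinity. The proof uses gas particles that hit the ball exactly once. These give a forward-backward martingale decomposition of the displacement, and an approximate semigroup property with a polynomial error.
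\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The diffusive limit for the Rayleigh gas}

The Rayleigh gas consists of a hard ball in $\R^d$ and infinitely many point particles, which collide with the ball but not with each other. We choose units in which the ball has radius one and the gas particles have unit mass and unit temperature. Two parameters remain: the mass $M$ of the ball and the density $\rho$ of the gas.

All motion is free except at collisions. Suppose a particle with velocity $v$ meets the ball, which has velocity $V$, at the point with outward normal $n$. The new velocities are
\begin{equation}\label{eq:rule}
V'=V-\kappa wn,\qquad v'=v+M\kappa wn,\qquad w=(V-v)\cdot n>0,\quad \kappa=\frac2{M+1}.
\end{equation}
Let $g$ be the standard Gaussian density, $g_1$ its one-dimensional version, and $g_M$ the centered Gaussian density with covariance $M^{-1}\mathrm{Id}$. At time zero the ball is at the origin and its velocity has density $g_M$. The gas is an independent Poisson process $\eta$ on $\{(x,v):|x|>1\}$ with intensity
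\[
d\mu=\rho\,g(v)\,dx\,dv.
\]
This is the Gibbs state, and we denote it by $\Prob$. The evolution is deterministic and reversible. We write $Q_t$ and $V_t$ for the position and velocity of the ball.

Einstein's theory \cite{Ein} predicts that $Q_t$ is a Brownian motion on large scales. The obstacle to a proof is memory. A particle that has been hit can be hit again, and the region swept by the ball is known to be empty. The usual remedy is to take a limit in which these effects vanish. Holley \cite{Hol} and D\"urr, Goldstein and Lebowitz \cite{DGL} let the mass of the ball tend to infinity, rescale the gas at the same time, and obtain an Ornstein--Uhlenbeck process on bounded time intervals. For fixed parameters the diffusive limit is a long-standing problem; see \cite{Spo}.

A similar limit is used for a quantum particle in a random potential of strength $\eps$. Erd\H os, Salmhofer and Yau \cite{ESY} derived diffusion up to times $\eps^{-2-c}$ as $\eps\to0$. Hern\'andez \cite{Her} gave a new proof, valid for $d\geq2$, by showing that the averaged evolution hardly changes when the environment is resampled. This is an approximate semigroup property. The goal behind such results is diffusion for all times at a fixed strength of interaction. Here we reach that goal for the Rayleigh gas, by proving a semigroup property whose error is summable over all time scales.

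\subsection{Statement of the main results}

\begin{theorem}\label{thm:main}
Let $d\geq3$, $\rho>0$ and $M\geq400$. There is a constant $D=D(d,\rho,M)\in(0,\infty)$ such that, as $T\to\infty$,
\[
\big(T^{-1/2}Q_{Tt}\big)_{t\geq0}\ \Longrightarrow\ \big(\sqrt{2D}\,B_t\big)_{t\geq0}
\]
in $C([0,\infty);\R^d)$, where $B$ is a standard Brownian motion. The convergence holds under $\Prob$ and under every initial law that is absolutely continuous with respect to $\Prob$. Moreover, for some $c>0$,
\begin{equation}\label{eq:msd}
\E|Q_t|^2=2dDt+O(t^{1-c}),\qquad t\to\infty.
\end{equation}
\end{theorem}

A ball that is dragged through the gas at a small constant velocity $V$ feels the mean force $-\gamma V+o(|V|)$, where
\begin{equation}\label{eq:gamma}
\gamma=\frac{2\rho|\mathbf S^{d-1}|}{d}\int_0^\infty w^3g_1(w)\,dw=\frac{4\rho|\mathbf S^{d-1}|}{d\sqrt{2\pi}}.
\end{equation}
For $d=3$ this is the drag coefficient of Epstein \cite{Eps}. Einstein's formula says that the diffusion constant is the temperature divided by the drag. Our second result confirms it for large mass, with the long-time limit taken first.

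\begin{theorem}\label{thm:einstein}
For $d\geq3$ and $\rho>0$ we have $\lim_{M\to\infty}D(d,\rho,M)=1/\gamma$.
\end{theorem}

The number $400$ is only what our estimates give. We expect Theorem~\ref{thm:main} to hold for every $M>0$ and also for $d=2$, but we prove neither extension. We also prove nothing new about the Schr\"odinger equation.

\subsection{A heuristic sketch of the argument}

This subsection only describes the ideas; the proofs begin in Section~\ref{sec:outline}.

\subsubsection{Long memory is rare}
If a freely moving particle is near the ball at two given times that are $s$ apart, then its velocity is determined up to $O(1/s)$. Such particles have total intensity $O(s^{-d})$, whatever the path of the ball. We sum over pairs of times on opposite sides of $0$. The expected number of particles that carry information across time $0$ by a flight longer than $s$ is then $O(s^{2-d})$. This says nothing about short recollisions, and we never try to exclude those.

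\subsubsection{Clean collisions}
Call a collision \emph{clean} if the particle never meets the ball at any other time. A clean collision changes $V$ and has no other effect. It can be inserted in almost every configuration of the gas, provided the particle is fast enough to outrun the ball. When the ball is heavy, this cost in speed is integrable.

We construct a weight $\varphi$ on clean collisions that is even under time reversal and whose expected rate, given the past, is $\xi\cdot V_t$. Here $\xi$ is a fixed unit vector. Then $\sum\varphi-\xi\cdot Q_t$ is nearly a martingale. By time reversal, $\sum\varphi+\xi\cdot Q_t$ is nearly a backward martingale. Subtracting the two gives $|Q_t|=O(\sqrt t)$.

\subsubsection{The semigroup property}
Suppose some information about the past survives for a very long time. Then there is a function of the past that nearly equals a function of the future. Inserting a clean collision between the two shows that this function hardly depends on the intermediate velocity of the ball. We may therefore resample that velocity many times, which freezes the ball. A frozen convex body has no recollisions, so the past and the future become almost independent. The function must then be almost constant.

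\subsection{A short review of related works}

In one dimension, Harris \cite{Har} and Spitzer \cite{Spi} proved convergence to Brownian motion for $M=1$, when collisions just exchange velocities. For other masses, Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST} proved diffusive upper and lower bounds. In higher dimensions, the results at fixed parameters that we know of concern modified models. Erd\H os and Tuyen \cite{ET} proved ergodic properties in the presence of a semipermeable barrier. Boldrighini and Soloveitchik \cite{BoS} proved diffusion for a rod in a gas whose particles leave the interaction region in bounded time. To our knowledge, Theorem~\ref{thm:main} is the first invariance principle for the unmodified model in a dimension larger than one.

Kinetic limits for a tagged particle have been derived in an interacting dilute gas \cite{BGS1,BGS2} and in a free gas with mean field interaction \cite{BL}. For fixed scatterers, see \cite{BuS} for the periodic case and \cite{LT} for the random case at low density. On the quantum side, De Roeck and Kupiainen \cite{DK} proved diffusion for all times for a particle weakly coupled to phonons. Recent work on the Anderson model includes \cite{BDH} and the preprint \cite{OAI}.

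Several ideas below come from elsewhere. The plan of deducing diffusion from an approximate semigroup property is taken from \cite{Her}, where adjacent time intervals are also separated by stretches of modified dynamics. Forward-backward martingale decompositions are due to Lyons and Zheng \cite{LZ}. Lemma~\ref{lem:sum} is a form of Hannan's criterion \cite{Han}. Lemma~\ref{lem:stop} is the standard Markov property of stopping sets \cite{Zuy}. The lower bound is a Cram\'er--Rao inequality. What we believe to be new is the use of clean collisions to build the decomposition and to freeze the ball.

\section{Detailed outline of the proof}\label{sec:outline}

Throughout, $d\geq3$, $M\geq400$, $\xi$ is a unit vector, and $p=2.1$. Constants $C,c$ may depend on $d$, on $\rho$, and on the function $\chi$ chosen in Section~\ref{sec:clean}. They may depend on $M$ only in this section and in Section~\ref{sec:mixing}.

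For an interval $I$, let $\cG_I$ be generated by $(V_t)_{t\in I}$ and by the time, the normal and the particle velocities of every collision in $I$. Define
\[
\alpha(T)=\sup\big\{|\Prob(A\cap B)-\Prob(A)\Prob(B)|:A\in\cG_{(-\infty,0]},\ B\in\cG_{[T,\infty)}\big\}.
\]
The theorems follow from four propositions.

\begin{proposition}[Diffusive upper bound]\label{prp:upper}
For all $t\geq0$, $\|Q_t\|_{L^p}\leq C\sqrt t$.
\end{proposition}

\begin{proposition}[Approximate semigroup property]\label{prp:mix}
For all $T\geq1$, $\alpha(T)\leq CT^{-c}$.
\end{proposition}

\begin{proposition}[Diffusive lower bound]\label{prp:lower}
There are finite constants $\Gamma_M$, tending to $\gamma/2$ as $M\to\infty$, such that $\E(\xi\cdot Q_t)^2\geq t^2/(M+\Gamma_Mt)$.
\end{proposition}

\begin{proposition}[Sharp upper bound]\label{prp:sharp}
As $n\to\infty$ through the integers,
\[
\limsup_{M\to\infty}\ \limsup_{n\to\infty}\ n^{-1}\E(\xi\cdot Q_n)^2\leq2/\gamma.
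\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:einstein}]
The velocity process is stationary by Lemma~\ref{lem:flow} below. Put $\sigma^2(t)=\E(\xi\cdot Q_t)^2$, which does not depend on $\xi$. Then
\[
\sigma^2(t+s)-\sigma^2(t)-\sigma^2(s)=-2\,\E[(\xi\cdot Q_{-t})(\xi\cdot Q_s)].
\]
Assume $t+s\geq1$ and let $\ell=\min\{s,\sqrt{t+s}\}$. Write $Q_s=Q_\ell+(Q_s-Q_\ell)$. By Proposition~\ref{prp:upper}, the first part contributes at most $C(t+s)^{3/4}$. For the second part we use Davydov's inequality \cite{Dav}:
\[
|\Cov(X,X')|\leq C\alpha(\ell)^{1-2/p}\|X\|_p\|X'\|_p
\]
when $X$ is $\cG_{(-\infty,0]}$-measurable and $X'$ is $\cG_{[\ell,\infty)}$-measurable. With Proposition~\ref{prp:mix} this gives
\[
|\sigma^2(t+s)-\sigma^2(t)-\sigma^2(s)|\leq C(t+s)^{1-c}.
\]
Hence $\lim_k2^{-k}\sigma^2(2^kt)$ exists, is additive in $t$, and differs from $\sigma^2(t)$ by $O(t^{1-c})$ for $t\geq1$. A nonnegative additive function is linear, so the limit has the form $2Dt$. This proves \eqref{eq:msd}. Proposition~\ref{prp:lower} gives $2D\geq1/\Gamma_M>0$. Together with Proposition~\ref{prp:sharp}, it also gives Theorem~\ref{thm:einstein}.

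Since $p>2$, Proposition~\ref{prp:upper} and Kolmogorov's criterion show that the rescaled paths are tight. Any limit point is continuous and has stationary increments. Its increments over separated intervals are independent by Proposition~\ref{prp:mix}, and continuity extends this to adjacent intervals. So the limit is a Brownian motion, possibly with drift. The $L^p$ bound lets us pass to the limit in the first two moments. The drift is therefore zero and the covariance is $2Dt\,\mathrm{Id}$.

Finally let the initial law be $f\Prob$. The law of $Q$ depends only on $\E[f|\cG_\R]$. In $L^1$ this is a limit of bounded $\cG_{[-H,H]}$-measurable densities. By Proposition~\ref{prp:mix}, each of those is asymptotically independent of the rescaled path after time $\sqrt T$. The part of the path before that time is negligible.
\end{proof}

Section~\ref{sec:tubes} collects facts about the equilibrium dynamics, and Section~\ref{sec:clean} estimates the supply of clean collisions. The four propositions are proved, in order, in Sections~\ref{sec:upper}--\ref{sec:mass}.

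\section{Collisions, tubes and stopping sets}\label{sec:tubes}

\subsection{The collision measure}

Let $\Theta_t(V,\eta)=(V_t,\eta_t)$ be the flow seen from the ball. Positions are measured from its center, and velocities are left unchanged. A collision $\mathbf c$ is described by the incoming data $(V,n,v)$ and by the configuration $\eta$ of the \emph{other} particles. Define
\[
d\nu=\rho\,w_+\,g_M(V)g(v)\,dV\,dn\,dv\,d\Prob(\eta).
\]
The following standard lemma is proved in Appendix~\ref{sec:existence}.

\begin{lemma}\label{lem:flow}
Almost surely the motion is defined for all times. There are finitely many collisions in each bounded interval, and each is transversal and involves one particle. The flow $\Theta_t$ preserves $\Prob$, and changing the sign of all velocities reverses it. If $t_i$ and $\mathbf c_i$ are the times and data of the collisions, then for $F\geq0$,
\begin{equation}\label{eq:palm}
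\E\sum_iF(t_i,\mathbf c_i)=\iint F(t,\mathbf c)\,d\nu(\mathbf c)\,dt.
\end{equation}
\end{lemma}

By \eqref{eq:rule}, the pair $(V,V')$ determines $n$, $w$ and the normal components
\begin{equation}\label{eq:normal}
v\cdot n=V\cdot n-w,\qquad v'\cdot n=V'\cdot n+w.
\end{equation}
The remaining datum is the common tangential component $y\in n^\perp$ of $v$ and $v'$. In these variables $d\nu=g(y)\,dy\,d\beta$, where
\begin{equation}\label{eq:b}
d\beta=b(V,V')\,dV\,dV'\,d\Prob(\eta),\qquad
b(V,V')=\rho\kappa^{-d}w^{2-d}g_M(V)\,g_1(V\cdot n-w).
\end{equation}
Conservation of energy gives $b(V,V')=b(V',V)$. Also $\int b\,dV'\leq C(1+|V|)g_M(V)$. So for $f\geq0$,
\begin{equation}\label{eq:marginal}
\int\big(f(V,\eta)+f(V',\eta)\big)\,d\beta\leq C\,\E[(1+|V|)f].
\end{equation}

\subsection{Stopping sets}

We use Mecke's formula
\[
\E\sum_{z\in\eta}F(z,\eta-\delta_z)=\int\E F(z,\eta)\,d\mu(z)
\]
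and its version for $k$-tuples of distinct points \cite[Chapter 4]{LP}. A set $S(\eta)$ is a \emph{stopping set} if $S(\eta')=S(\eta)$ whenever $\eta'$ agrees with $\eta$ on $S(\eta)$. We also require that $\mu(S)$ and $\eta(S)$ be almost surely finite.

\begin{lemma}\label{lem:stop}
Let $S,S_1,S_2$ be stopping sets.
\begin{enumerate}
\item[(a)] For $f\geq0$, $\E\sum_{z\in\eta\cap S_1\cap S_2}f(z)=\E\int_{S_1\cap S_2}f\,d\mu$.
\item[(b)] On configurations $\mathbf z$ of $k$ points, the law of $\eta|_S$ is
\[
\frac1{k!}\,e^{-\mu(S(\mathbf z))}\,\One_{\mathbf z\subset S(\mathbf z)}\,d\mu^{\otimes k}(\mathbf z).
\]
Given $\eta|_S$, the rest of $\eta$ is a Poisson process on $S^c$ with intensity $\mu$.
\item[(c)] If $F_i\in[0,1]$ is a function of $\eta|_{S_i}$, then $|\Cov(F_1,F_2)|\leq2\,\E\mu(S_1\cap S_2)$. Here $S_i$ and $F_i$ may also depend on a variable $\zeta_i$, provided $\zeta_1,\zeta_2,\eta$ are independent.
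\end{enumerate}
\end{lemma}

\begin{proof}
The stopping property shows that $z\in S(\eta+\delta_z)$ if and only if $z\in S(\eta)$. So (a) is Mecke's formula. A finite subset $\mathbf z$ of $\eta$ equals $\eta|_S$ exactly when $\mathbf z\subset S(\mathbf z)$ and no other point of $\eta$ lies in $S(\mathbf z)$. The formula for $k$-tuples then gives (b).

For (c), form $\eta'$ by replacing $\eta$ on $S_1(\eta)$ with an independent copy $\tilde\eta$. By (b), $\eta'$ is a Poisson process independent of $F_1$. We have $F_2(\eta')=F_2(\eta)$ unless $\eta$ or $\tilde\eta$ has a point in $S_1(\eta)\cap S_2(\eta)$. Each of these two events has probability at most $\E\mu(S_1\cap S_2)$, the first by (a).
\end{proof}

For a compact interval $I\ni0$, define the \emph{tube}
\[
S_I=\{(x,v):|x+tv-Q_t|\leq1\text{ for some }t\in I\}.
\]
On the null set where the motion is undefined, let $S_I$ be the whole space. The points of $\eta$ in $S_I$ are exactly the particles that hit the ball during $I$. Adding or deleting particles outside $S_I$ does not change the path on $I$. So for fixed $V_0$ the tube is a stopping set, and $\cG_I$ is generated by $V_0$ and $\eta|_{S_I}$.

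By stationarity, $\sup_{t\in I}|Q_t|\leq\int_I|V_t|\,dt$ has all moments. When this supremum is at most $j$, the tube lies in $\{|x|\leq1+j+|I||v|\}$. Summing over $j$ with the Cauchy--Schwarz inequality, we find that
\begin{equation}\label{eq:moments}
\sum_{(x,v)\in\eta\cap S_I}(1+|v|^2)\quad\text{and}\quad\int_{S_I}(1+|v|^2)\,d\mu\quad\text{have all moments},
\end{equation}
with bounds independent of $M$.

\subsection{Lines that meet the path twice}

For a path $Q$ and $s\geq2$, let $O_s$ be the set of $(x,v)$ for which there are times $t_1\leq0\leq t_2$ with
\[
t_2-t_1\geq s,\qquad |x+t_iv-Q_{t_i}|\leq2+|v|\quad(i=1,2).
\]

\begin{lemma}\label{lem:overlap}
Let $Q$ be any random continuous path such that the moments of $R_k=\sup_{k\leq t\leq k+1}|Q_t-Q_k|$ are bounded uniformly in $k\in\mathbf Z$. Then $\E\mu(O_s)\leq Cs^{2-d}$.
\end{lemma}

\begin{proof}
Suppose $t_1\in[k,k+1)$ and $t_2\in[l,l+1)$, and put $R=2+R_k+R_l$. Then $|x+jv-Q_j|\leq R(1+|v|)$ for $j=k,l$. For fixed $v$ this confines $x$ to a volume $CR^d(1+|v|)^d$. It also forces
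\[
\Big|v-\frac{Q_l-Q_k}{l-k}\Big|\leq\frac{2R(1+|v|)}{l-k}.
\]
Decompose into the shells $j\leq|v|<j+1$ and use the decay of $g$. The measure of such $(x,v)$ is at most $CR^{2d}(l-k)^{-d}$. Now sum over $k\leq0\leq l$ with $l-k\geq s/2$.
\end{proof}

\section{The geometry of clean collisions}\label{sec:clean}

\subsection{Bounds on the speed of the ball}

Define a neighborhood of the ball in phase space, its energy, and the largest average speeds of the ball in each direction of time:
\[
\cN=\{(x,v):|x|\leq2+|v|\},\qquad \cE(\eta)=\sum_{(x,v)\in\eta\cap\cN}|v|^2,\qquad K_\pm(V,\eta)=\sup_{t>0}\frac{|Q_{\pm t}|}t.
\]

\begin{lemma}\label{lem:tails}
Let $X$ be $K_+$, $K_-$ or $(|V|^2+\cE/M)^{1/2}$, evaluated at $(V,\eta)$ or at $(V',\eta)$. Then $\int\exp(\frac5{12}MX^2)\,d\beta\leq C$.
\end{lemma}

\begin{proof}
By \eqref{eq:marginal} and H\"older's inequality, it suffices to bound $\exp(\frac5{12}MX^2)$ in $L^{1.1}(\Prob)$. Note that $1.1\cdot\frac5{12}<\frac12$. For the third choice of $X$, the bound follows from the Gaussian law of $V$ and the formula $\E e^{\theta\cE}=\exp\int_\cN(e^{\theta|v|^2}-1)\,d\mu$. For $K_\pm$, Jensen's inequality gives
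\[
e^{\theta K_\pm^2}\leq\sup_{t>0}\frac1t\int_0^te^{\theta|V_{\pm s}|^2}\,ds,
\]
and we apply the maximal ergodic theorem in $L^{1.1}$.
\end{proof}

\subsection{A family of velocity jumps}

Fix a smooth radial function $\chi$ on $\R^d$ with $\int\chi=1$, supported in $\{a_1\leq|\cdot|\leq a_2\}$, where $0<a_1\leq3$. Put
\[
\Lambda=3/a_1,\qquad\tau=\lceil2+10/a_1\rceil,\qquad\lambda=\tfrac12\big((a_2+1)^2+41\big),
\]
and assume that
\begin{equation}\label{eq:mass}
M\geq12\Lambda^2\lambda.
\end{equation}
Except in Section~\ref{sec:mass} we take $a_1=3$ and $a_2=4$. Then \eqref{eq:mass} reads $M\geq396$.

For fixed $\eta$, define
\[
K(V)=\big(1+\Lambda^2(|V|^2+\cE(\eta)/M)\big)^{1/2},\qquad
h(V,U)=\frac1{(\kappa K(V))^d}\,\chi\Big(\frac{U-V}{\kappa K(V)}\Big).
\]
Thus $\int h(V,U)\,dU=1$. We also set
\[
q(V,U)=g_M(V)\big((1+|V|)|h(V,U)|+M^{-1}|\nabla_Vh(V,U)|\big).
\]
By \eqref{eq:mass}, $10a_2\Lambda\kappa\leq1$. So wherever $q(V,U)>0$,
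\begin{equation}\label{eq:support}
a_1\kappa K(V)\leq|U-V|\leq a_2\kappa K(V)\leq0.1\,K(V)/\Lambda.
\end{equation}

\subsection{The supply of clean collisions}

Given a collision $(V,V',y,\eta)$, let $Q^-$ be the backward path of the state $(V,\eta)$ and $Q^+$ the forward path of the state $(V',\eta)$. Both are computed without the colliding particle. Put
\[
K_*=\max\{K_-(V,\eta),K_+(V',\eta)\}.
\]
None of these objects depends on $y$.

\begin{definition}\label{def:clean}
The collision is \emph{clean} if
\begin{align*}
|n+tv'-Q^+_t|&>1\ \text{ for }t>0,&|n+tv'-Q^+_t|&>2+|v'|\ \text{ for }t\geq\tau,\\
|n+tv-Q^-_t|&>1\ \text{ for }t<0,&|n+tv-Q^-_t|&>2+|v|\ \text{ for }t\leq-\tau.
\end{align*}
Let $\cC=\cC(V,V',\eta)$ be the set of $y$ for which this holds, and let $Z$ be its Gaussian measure. For $s\geq\tau$, define $\cC_s\supset\cC$ and $Z_s\geq Z$ in the same way, imposing the conditions only for $t\leq s$.
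\end{definition}

For a clean collision, the true path is $Q^-$ in the past and $Q^+$ in the future. The particle has no other collision, and it is outside $\cN$ for $|t|\geq\tau$. Define
\[
W=\frac{q(V,V')+q(V',V)}{b(V,V')\,Z(V,V',\eta)},
\]
with $W=0$ where the numerator vanishes.

\begin{lemma}\label{lem:supply}
We have $\int W^5\,d\beta\leq C$. In particular, $Z>0$ almost everywhere on the support of the numerator.
\end{lemma}

\begin{proof}
Suppose $q(V,V')>0$ and write $K=K(V)$. The other case is the same with $K=K(V')$, since $b$ is symmetric. By \eqref{eq:support}, we have $3K/\Lambda\leq w\leq a_2K$, and both $|V|$ and $|V'|$ are at most $1.1K/\Lambda$.

First consider times $|t|\leq1/(2K)$. As long as $|Q^\pm_t|\leq1$, the ball meets only particles that started in $\cN$. By conservation of energy and \eqref{eq:support}, its speed is then at most
\[
\big(\max\{|V|,|V'|\}^2+\cE/M\big)^{1/2}\leq1.1K/\Lambda.
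\]
So it moves at most $0.55$, and the speed bound holds on the whole interval. By \eqref{eq:normal}, both $v'\cdot n$ and $-v\cdot n$ are at least $1.9K/\Lambda$. Taking components along $n$, we see that the particle does not touch the ball for $0<|t|\leq1/(2K)$, whatever $y$ is.

Now suppose $|y|>2K_*+4K$. For $t>0$,
\[
|n+tv'-Q^+_t|\geq(|v'|-K_*)t-1.
\]
This exceeds $1$ for $t\geq1/(2K)$, and it exceeds $2+|v'|$ for $t\geq2$. The same holds in the past, so $y\in\cC$. Since $y$ has at least two components,
\[
Z\geq e^{-(2K_*+4K)^2/2}\geq e^{-4K_*^2-16K^2}.
\]

Next, $q(V,V')\leq C\kappa^{-d}Kg_M(V)$ and $|V\cdot n-w|\leq(a_2+1)K$. So \eqref{eq:b} gives
\[
q/b\leq C\exp\big(\tfrac12((a_2+1)^2+1)K^2\big).
\]
Altogether $W\leq C\exp(\lambda\max\{K(V),K(V'),K_*\}^2)$. By \eqref{eq:mass}, $5\lambda\Lambda^2\leq\frac5{12}M$, and Lemma~\ref{lem:tails} completes the proof.
\end{proof}

The next lemma shows that cleanliness is usually decided early.

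\begin{lemma}\label{lem:late}
For $s\geq\tau$, $\int(Z_s-Z)\,d\beta\leq Cs^{1-d}$.
\end{lemma}

\begin{proof}
By \eqref{eq:palm}, the expected number of collisions at times $t_1\in(-s,0)$ with $y\in\cC_s\setminus\cC$ equals $s\int(Z_s-Z)\,d\beta$. After such a collision the particle moves freely until it re-enters $\cN$ at a time $t_2>t_1+s>0$. Distinct collisions of this kind therefore involve distinct particles.

Let $z$ be the state of such a particle at time $0$. Deleting $z$ does not change the path on $[t_1,t_2]$. So $z$ belongs to the set $O_s$ of the state $(V_0,\eta-\delta_z)$. By Mecke's formula and Lemma~\ref{lem:overlap}, the expected number of such $z$ is at most $Cs^{2-d}$.
\end{proof}

\section{Bounding the displacement}\label{sec:upper}

\subsection{The weight on clean collisions}

For fixed $\eta$, put
\[
J_0(V,U)=-\frac1M\,\xi\cdot\nabla_V\big(g_M(V)h(V,U)\big),\qquad J(V,V')=J_0(V,V')-J_0(V',V).
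\]
Then $|J_0|\leq q$. Since $\int h\,dU=1$, we have $\int J_0\,dU=(\xi\cdot V)g_M(V)$. Since $h(\cdot,U)$ has compact support by \eqref{eq:support}, we have $\int J_0\,dV=0$. Therefore, for every $V$ and $\eta$,
\begin{equation}\label{eq:div}
\int J(V,V')\,dV'=(\xi\cdot V)\,g_M(V).
\end{equation}
Define a function of the collision data, and a random variable, by
\[
\varphi=\frac{J\,\One_{y\in\cC}}{b\,Z},\qquad Y=\sum_{0<t_i\leq1}\varphi(\mathbf c_i)-\xi\cdot Q_1.
\]
We set $\varphi=0$ where $J=0$. Note that $|\varphi|\leq W$.

Time reversal sends $(V,V',y)$ to $(-V',-V,-y)$ and reverses the velocities in $\eta$. It preserves $b$, $Z$ and cleanliness. It also preserves $J$, because $J$ is antisymmetric and $J_0(-V,-U)=-J_0(V,U)$. Thus $\varphi$ is even under time reversal, while displacements are odd. Write
\[
Y_{[n]}=\sum_{k=0}^{n-1}Y\circ\Theta_k=\sum_{0<t_i\leq n}\varphi(\mathbf c_i)-\xi\cdot Q_n.
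\]
By reversibility and stationarity, $Y_{[n]}$ has the same law as $Y_{[n]}+2\xi\cdot Q_n$. Hence
\begin{equation}\label{eq:LZ}
\|\xi\cdot Q_n\|_r\leq\|Y_{[n]}\|_r\qquad(r\geq1).
\end{equation}

\subsection{An approximate martingale}

Let $\cF_t$ be generated by $(V_s,\eta_s|_\cN)$ for $s\leq t$.

\begin{lemma}\label{lem:Y}
We have $\|Y\|_p\leq C$ and $\E[Y|\cF_{-\tau}]=0$. For $s\geq1$,
\[
\|Y-\E[Y|\cF_s]\|_p\leq Cs^{-0.509}.
\]
\end{lemma}

\begin{proof}
Let $N=\eta(S_{[0,1]})$, which has all moments by \eqref{eq:moments}. Suppose $F$ is supported on collisions with $y\in\cC_\tau$. At most $N$ such collisions occur in $(0,1]$, because they involve distinct particles. So H\"older's inequality and \eqref{eq:palm} give
\begin{equation}\label{eq:holder}
\Big\|\sum_{0<t_i\leq1}F(\mathbf c_i)\Big\|_p\leq\Big\|N\Big(\sum_{0<t_i\leq1}|F(\mathbf c_i)|^{2.2}\Big)^{1/2.2}\Big\|_p\leq C\|F\|_{L^{2.2}(\nu)}.
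\end{equation}
Taking $F=\varphi$ and using Lemma~\ref{lem:supply} proves the first claim.

Let $\Psi$ be bounded and $\cF_{-\tau}$-measurable, and put $\Psi_t=\Psi\circ\Theta_{-t}$. Consider a clean collision at a time $t\in(0,1]$. Deleting the colliding particle changes neither the earlier path nor the content of $\cN$ up to time $-\tau$. So $\Psi=\Psi_t(V,\eta)$, where $(V,V',y,\eta)$ are the data of the collision. Apply \eqref{eq:palm}, integrate first in $y$, and then use \eqref{eq:div}:
\begin{align*}
\E\Big[\Psi\sum_{0<t_i\leq1}\varphi(\mathbf c_i)\Big]
&=\int_0^1\!\!\int\Psi_t(V,\eta)\,J(V,V')\,dV'\,dV\,d\Prob(\eta)\,dt\\
&=\int_0^1\E[\Psi\,\xi\cdot V_t]\,dt=\E[\Psi\,\xi\cdot Q_1].
\end{align*}
This proves the second claim.

For the last claim let $s\geq\tau$ and $\varphi_s=J\One_{y\in\cC_s}/(bZ_s)$. The condition $y\in\cC_s$ holds exactly when the inequalities of Definition~\ref{def:clean} hold up to time $s$ for the true path. In that case $Q^\pm$ agree with the true path up to time $s$, and this determines $Z_s$. The function $J$ depends on $\eta$ only through $\eta|_\cN$. Hence $\sum_{0<t_i\leq1}\varphi_s(\mathbf c_i)$ is $\cF_{s+1}$-measurable.

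We have $|\varphi-\varphi_s|\leq W$, and
\[
\int|\varphi-\varphi_s|\,g(y)\,dy=2\,\frac{|J|}{b}\,\frac{Z_s-Z}{Z_s}\leq2W(Z_s-Z).
\]
Since $Z_s-Z\leq1$, Lemmas~\ref{lem:supply} and~\ref{lem:late} give
\[
\int|\varphi-\varphi_s|^{2.2}\,d\nu\leq2\int W^{2.2}(Z_s-Z)\,d\beta\leq C\big(s^{-2}\big)^{1-2.2/5}.
\]
Now use \eqref{eq:holder} and the inequality $2(\frac1{2.2}-\frac15)>0.509$.
\end{proof}

\begin{lemma}\label{lem:sum}
We have $\|Y_{[n]}\|_p\leq C\sqrt n$. Moreover, for every integer $m\geq1$,
\begin{equation}\label{eq:rate}
\limsup_{n\to\infty}\frac{\|Y_{[n]}\|_2}{\sqrt n}\leq\frac{\|Y_{[m]}\|_2}{\sqrt m}+Cm^{-c}.
\end{equation}
\end{lemma}

\begin{proof}
Write $Y=\sum_{j\geq0}Y^j$, where $Y^0=\E[Y|\cF_1]$ and $Y^j=\E[Y|\cF_{2^j}]-\E[Y|\cF_{2^{j-1}}]$. As $k$ runs through a residue class modulo $2^j+\tau$, the variables $Y^j\circ\Theta_k$ are martingale differences. Apply Burkholder's inequality in each class, and sum over the classes by Cauchy--Schwarz:
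\[
\|Y^j_{[n]}\|_p\leq C\sqrt{n(2^j+\tau)}\,\|Y^j\|_p\leq C2^{-0.009j}\sqrt n.
\]
Summing in $j$ gives the first claim.

Let $s$ be a power of two and $Y'=\E[Y|\cF_s]$. The same estimate gives $\|(Y-Y')_{[n]}\|_2\leq Cs^{-0.009}\sqrt n$. Also $Y'\circ\Theta_k$ is orthogonal to $Y'$ for $k\geq s+\tau$. So $\|Y'_{[n]}\|_2^2=an+O(s^2)$ for some $a$ independent of $n$. Choosing $s$ comparable to $m^{1/4}$ gives \eqref{eq:rate}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:upper}]
For integer $t$, combine \eqref{eq:LZ} with Lemma~\ref{lem:sum}. For other $t$, use the bound $\|Q_t-Q_s\|_p\leq C|t-s|$.
\end{proof}

\section{The approximate semigroup property}\label{sec:mixing}

\subsection{A long interval screens off the past}

\begin{lemma}\label{lem:screen}
Let $H\geq s\geq2$, and let $f\in[0,1]$ be $\cG_{[0,H]}$-measurable. Then
\[
\E\big|\E[f|\cG_{[-H,s]}]-\E[f|\cG_{[0,s]}]\big|\leq C/s.
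\]
\end{lemma}

\begin{proof}
Let $S_0=S_{[0,s]}$, and condition on $V_0$ and $\eta|_{S_0}$. By Lemma~\ref{lem:stop}(b), the remaining particles form a Poisson process. For this process $S_1=S_{[-H,s]}\setminus S_0$ and $S_2=S_{[0,H]}\setminus S_0$ are stopping sets. Their intersection lies in $O_s$.

Let $F$ be the indicator of an event in $\cG_{[-H,s]}$. Lemma~\ref{lem:stop}(c), applied conditionally, and Lemma~\ref{lem:overlap} give
\[
\big|\E\big[F\,(f-\E[f|\cG_{[0,s]}])\big]\big|\leq2\,\E\mu(O_s)\leq C/s.
\]
Choose the event on which the first conditional expectation in the statement is larger than the second.
\end{proof}

\subsection{Freezing the ball}

\begin{lemma}\label{lem:rigid}
Let $L\geq8$ be an integer and let $H>L$. Suppose $A,B\in[0,1]$ are measurable with respect to $\cG_{[-H,0]}$ and $\cG_{[L,H]}$ respectively, and that $\E|A-B|\leq\delta\leq1$. Then
\[
\Var A\leq C\big(L^{-1}+L^{4d+4}\delta^{1/4}\big),
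\]
with $C$ independent of $H$.
\end{lemma}

\begin{proof}
Put $A_t=A\circ\Theta_{-t}$ and $B_t=B\circ\Theta_{-t}$. These express $A$ and $B$ in terms of the state at time $t$.

\emph{Step 1: the velocity can be resampled.}
Let $e(t)=\E|A_t(V,\eta)-A_t(\tilde V,\eta)|$, where $\tilde V$ is an independent copy of $V$. We claim that
\begin{equation}\label{eq:e}
\int_0^Le(t)\,dt\leq CL\delta^{1/4}.
\end{equation}

At a clean collision at time $t\in(0,L)$, we have $A=A_t(V,\eta)$ and $B=B_t(V',\eta)$. The number $N_L$ of such collisions satisfies $\|N_L\|_2\leq CL$, by \eqref{eq:moments} and stationarity. So \eqref{eq:palm} gives
\[
\int_0^L\!\!\int Z\,|A_t(V,\eta)-B_t(V',\eta)|\,d\beta\,dt=\E\big[N_L|A-B|\big]\leq CL\delta^{1/2}.
\]
By \eqref{eq:marginal}, we also have $\int|A_t-B_t|(V',\eta)\,d\beta\leq C\delta^{1/2}$. Writing $\Delta_t=|A_t(V,\eta)-A_t(V',\eta)|$, we obtain
\begin{equation}\label{eq:Delta}
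\int_0^L\!\!\int Z\Delta_t\,d\beta\,dt\leq CL\delta^{1/2}.
\end{equation}

Fix $t$ and $\eta$. Let $\Phi=A_t(\cdot,\eta)$ and $\bar\Phi(V)=\int h(V,U)\Phi(U)\,dU$. Since $\int h\,dU=1$,
\[
g_M(V)\big(|\Phi-\bar\Phi|+|\nabla\bar\Phi|\big)(V)\leq C\int q(V,U)\,|\Phi(U)-\Phi(V)|\,dU.
\]
We now use the Gaussian Poincar\'e inequality in $L^1$ \cite{Pis}, which states that $\E|\bar\Phi(V)-\bar\Phi(\tilde V)|\leq C\,\E|\nabla\bar\Phi(V)|$. Averaging over $\eta$ and using $q\leq WbZ$, we find
\[
e(t)\leq C\int WZ\Delta_t\,d\beta\leq C\Big(\int W^2\,d\beta\Big)^{1/2}\Big(\int Z\Delta_t\,d\beta\Big)^{1/2}.
\]
Lemma~\ref{lem:supply} and \eqref{eq:Delta} now give \eqref{eq:e}.

\emph{Step 2: a modified evolution.}
Let $m=L^{4d+3}$. By \eqref{eq:e}, there is $\theta\in(0,1/m)$ such that the times $s_j=\theta+j/m$, $0\leq j<mL$, satisfy
\[
\sum_je(s_j)\leq CmL\delta^{1/4}.
\]
Let $s_*$ be one of these times within $1/m$ of $L/2$. At time $s_*$ take a Poisson gas $\eta$, and run the dynamics forward and backward from it. At each $s_j$, including $s_*$, give the ball a new independent velocity with density $g_M$. The forward and backward evolutions use separate families of velocities.

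Call the resulting state $\omega_t$ and the path $\tilde Q$. Each $\omega_t$ has law $\Prob$. The two one-sided limits at $s_j$ have the joint law of $(V,\eta)$ and $(\tilde V,\eta)$. The quantity $A_t(\omega_t)$ changes only at the times $s_j$. So $\tilde A=A(\omega_0)$ and $\tilde B=B_L(\omega_L)$ satisfy
\begin{equation}\label{eq:AB}
\E|\tilde A-\tilde B|\leq\sum_je(s_j)+\delta\leq CL^{4d+4}\delta^{1/4}.
\end{equation}

\emph{Step 3: the ball hardly moves.}
Let $\eps=\sup\{|\tilde Q_t-\tilde Q_{s_*}|:|t-s_*|\leq L/4\}$. In each step of length $1/m$, compare $\tilde Q$ with straight motion at the newly sampled velocity. The straight motions form a centered random walk, whose maximum has mean at most $C\sqrt{L/m}$ by Doob's inequality. By \eqref{eq:palm}, the deviation in one step has mean at most $m^{-2}\int|V-V'|\,d\nu\leq Cm^{-2}$. Hence
\[
\E\eps\leq C\sqrt{L/m}=CL^{-2d-1}.
\]
By stationarity, $\E\eps^{2d-1}\leq CL^{2d-1}$. The Cauchy--Schwarz inequality then gives $\E\eps^d\leq C/L$.

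\emph{Step 4: independence.}
Take $s_*$ as the origin of time. Let $S_1$ and $S_2$ be the tubes of $\tilde Q$ over the original intervals $[-H,s_*]$ and $[s_*,H]$. They are stopping sets for $\eta$. The variable $\tilde A$ is a function of $\eta|_{S_1}$ and the backward velocities, and $\tilde B$ is a function of $\eta|_{S_2}$ and the forward velocities.

A line in $S_1\cap S_2$ touches the ball both before and after $s_*$. If the two contacts are at least $L/4$ apart in time, then the line lies in the set $O_{L/4}$ of $\tilde Q$. Otherwise both contact points lie within $1+\eps$ of $\tilde Q_{s_*}$. By convexity, the particle is then in the shell $1<|x|\leq1+\eps$ at time $s_*$. So Lemmas~\ref{lem:stop}(c) and~\ref{lem:overlap} give
\[
|\Cov(\tilde A,\tilde B)|\leq CL^{2-d}+C\,\E(\eps+\eps^d)\leq C/L.
\]
Finally, $\Var A=\Var\tilde A\leq|\Cov(\tilde A,\tilde B)|+\E|\tilde A-\tilde B|$, and we use \eqref{eq:AB}.
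\end{proof}

\subsection{The proof of Proposition~\ref{prp:mix}}

We may assume that $T$ is large. Let $H>T$, let $f$ be the indicator of an event in $\cG_{[T,H]}$, and put $f_t=\E[f|\cG_{[-H,t]}]$. Choose
\[
s=\lceil T^{1/3}\rceil,\qquad L=\lceil T^{1/(12(4d+5))}\rceil.
\]
The interval $[0,T]$ contains at least $T/(4s)$ disjoint blocks of length $L+s$. The increments of the martingale $f_t$ over these blocks are orthogonal. So for one block $[t,t+L+s]$,
\[
\|f_{t+L+s}-f_t\|_2\leq2\sqrt{s/T}.
\]
Put $A=f_t$ and $B=\E[f|\cG_{[t+L,t+L+s]}]$. By Lemma~\ref{lem:screen} and stationarity, $\E|f_{t+L+s}-B|\leq C/s$. Hence $\E|A-B|\leq CT^{-1/3}$.

Lemma~\ref{lem:rigid}, shifted by $t$, now gives $\Var f_0\leq\Var f_t\leq C/L$. So the covariance of $f$ with the indicator of any event in $\cG_{[-H,0]}$ is at most $CL^{-1/2}$. Letting $H\to\infty$ proves the proposition. \qed

\section{A lower bound from Galilean invariance}\label{sec:lower}

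In this section we prove Proposition~\ref{prp:lower}. Fix $t$ and let $S=S_{[0,t]}$. Let $\Prob_u$ and $\mu_u$ be obtained from $\Prob$ and $\mu$ by adding $u\xi$ to every velocity. By Lemma~\ref{lem:stop}(b), the density of $\Prob_u$ with respect to $\Prob$ on $\cG_{[0,t]}$ has logarithm
\[
M\Big(u\,\xi\cdot V_0-\frac{u^2}2\Big)+\sum_{\eta\cap S}\Big(u\,\xi\cdot v-\frac{u^2}2\Big)-\mu_u(S)+\mu(S).
\]
Its first two derivatives in $u$ are
\begin{align*}
\Xi_u&=M(\xi\cdot V_0-u)+\sum_{\eta\cap S}(\xi\cdot v-u)-\int_S(\xi\cdot v-u)\,d\mu_u,\\
\partial_u\Xi_u&=-M-\eta(S)-\int_S\big((\xi\cdot v-u)^2-1\big)\,d\mu_u.
\end{align*}
By Galilean invariance, the law of $(\xi\cdot Q_t-ut,\ \Xi_u,\ \partial_u\Xi_u)$ under $\Prob_u$ does not depend on $u$. These variables have all moments by \eqref{eq:moments}. So Fubini's theorem justifies the identity
\[
\E_1F_1-\E_0F_0=\int_0^1\E_u[\partial_uF_u+F_u\Xi_u]\,du
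\]
for the three choices $F_u=1$, $F_u=\xi\cdot Q_t$ and $F_u=\Xi_u$. Write $\Xi=\Xi_0$. Using Lemma~\ref{lem:stop}(a) and \eqref{eq:palm}, we obtain $\E\Xi=0$ and
\begin{equation}\label{eq:score}
\E[(\xi\cdot Q_t)\,\Xi]=t,\qquad\E\Xi^2=M+\E\sum_{\eta\cap S}(\xi\cdot v)^2\leq M+t\int(\xi\cdot v)^2\,d\nu.
\end{equation}
This already gives a diffusive lower bound. To get the sharp constant, we remove the tangential velocities from $\Xi$.

Let $\cD$ be the set of collisions with $\min\{v'\cdot n,-v\cdot n\}>K_*$. This condition does not involve $y$. Taking components along $n$ shows that the particle has no other collision. The condition is equivalent to the same inequality with $K_*$ computed from the true path. Changing $y$ in a collision of $\cD$ therefore leaves the path unchanged. It also leaves unchanged all other collisions and their membership in $\cD$. Put
\[
\Upsilon=\sum_{0<t_i\leq t,\ \mathbf c_i\in\cD}\xi\cdot y_i.
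\]
As a function of one such $y_i$, the variable $Q_t$ is constant, while each of $\Xi$ and $\Upsilon$ is $\xi\cdot y_i$ plus a constant. So \eqref{eq:palm} gives
\[
\E[(\xi\cdot Q_t)\Upsilon]=0,\qquad\E[\Xi\Upsilon]=\E\Upsilon^2=t\int_\cD(\xi\cdot y)^2\,d\nu.
\]
Combining this with \eqref{eq:score}, we get $\E[(\xi\cdot Q_t)(\Xi-\Upsilon)]=t$ and
\[
\E(\Xi-\Upsilon)^2\leq M+\Gamma_Mt,\qquad\Gamma_M=\int(\xi\cdot n)^2(v\cdot n)^2\,d\nu+\nu(\cD^c).
\]
The Cauchy--Schwarz inequality gives the bound in Proposition~\ref{prp:lower}.

As $M\to\infty$, Lemma~\ref{lem:tails} shows that $V$, $V'$ and $K_*$ tend to zero in $\nu$-measure. The marginal of $(n,w)$ converges in total variation to
\[
d\nu_\infty=\rho\,w\,g_1(w)\,dw\,dn.
\]
Hence $\nu(\cD^c)\to0$ by \eqref{eq:normal}. Dominated convergence and \eqref{eq:gamma} then give $\Gamma_M\to\int(\xi\cdot n)^2w^2\,d\nu_\infty=\gamma/2$. \qed

\section{The limit of large mass}\label{sec:mass}

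It remains to prove Proposition~\ref{prp:sharp}, which we do by optimizing over $\chi$. Let $\psi\in C_c^\infty(0,\infty)$ satisfy
\begin{equation}\label{eq:psi}
\int_0^\infty\psi(w)g_1(w)w^{2-d}\,dw=0,\qquad\int(\xi\cdot n)^2\,w\,\psi(w)\,d\nu_\infty=1.
\end{equation}
Define a radial function by
\[
\chi(w)=\rho\int_w^\infty\psi(s)g_1(s)s^{2-d}\,ds.
\]
By the first condition, $\chi$ is supported in an annulus. By the second and an integration by parts, $\int_{\R^d}\chi=1$. Sections~\ref{sec:clean} and~\ref{sec:upper} therefore apply to this $\chi$ for all large $M$, with constants independent of $M$.

\subsection{The limit of the weight}

We claim that $\varphi-\psi(w)\,\xi\cdot n\to0$ in $\nu$-measure as $M\to\infty$. Both terms vanish for $w<a_1$. Suppose $w\geq a_1$ and $|V|,|V'|,K_*\leq a_1/8$. Then both normal speeds in \eqref{eq:normal} are at least $7a_1/8$, so the particle has no other collision. For $t\geq\tau$,
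\[
|n+tv'-Q^+_t|-|v'|\geq\big(\tfrac12|v'|-K_*\big)t-1\geq\tfrac5{16}a_1\tau-1>2,
\]
and the same holds in the past. So the collision is clean for every $y$, and $\varphi=J/b$.

By Lemma~\ref{lem:tails}, $V,V',K_*\to0$ and $K(V),K(V')\to1$ in $\nu$-measure. Also $M\kappa\to2$ and $|\nabla(\kappa K)|\leq\kappa\Lambda\to0$. Since $V-V'=\kappa wn$, the definition of $J_0$ and \eqref{eq:b} give
\[
\frac{J_0(V,V')}{b(V,V')}=-\frac{\chi'(w)\,\xi\cdot n}{2\rho\,g_1(w)w^{2-d}}+o(1)=\tfrac12\psi(w)\,\xi\cdot n+o(1).
\]
Exchanging $V$ and $V'$ changes the sign of $n$. The term $-J_0(V',V)/b$ therefore has the same limit, and the claim follows.

\subsection{The proof of Proposition~\ref{prp:sharp}}

Fix $m$ and let $M\to\infty$, using the same gas for every $M$. By \eqref{eq:palm}, the maximal speed of the ball on $[0,m]$ tends to zero in probability. Almost surely only finitely many particles come near the origin in this time, and none of their lines is tangent to the unit sphere. So, with probability tending to one, each particle whose line crosses that sphere during $(0,m]$ collides exactly once, and there are no other collisions.

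The data $(n_i,w_i)$ thus converge to those for a fixed ball, which form a Poisson process of intensity $m\nu_\infty$. By the claim above and \eqref{eq:palm}, $Y_{[m]}$ converges in probability to the sum of $\psi(w)\,\xi\cdot n$ over this process. That sum has mean zero. By Lemma~\ref{lem:sum}, $Y_{[m]}$ is bounded in $L^p$ uniformly in $M$. Hence
\[
\lim_{M\to\infty}m^{-1}\|Y_{[m]}\|_2^2=I(\psi),\qquad I(\psi)=\int(\xi\cdot n)^2\psi(w)^2\,d\nu_\infty.
\]
Insert this into \eqref{eq:rate}, use \eqref{eq:LZ}, and let $m\to\infty$. The left side of Proposition~\ref{prp:sharp} is then at most $I(\psi)$.

The function $\psi_0(w)=2w/\gamma$ satisfies the second condition in \eqref{eq:psi}, and $I(\psi_0)=2/\gamma$. The functional in the first condition is unbounded on $L^2(wg_1\,dw)$, because $\int_0^1w^{3-2d}\,dw=\infty$. So its kernel in $C_c^\infty(0,\infty)$ is dense in that space. The functional in the second condition is bounded. We can therefore approximate $\psi_0$ by functions satisfying \eqref{eq:psi}, which completes the proof. \qed

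\appendix

\section{Elementary facts about the equilibrium dynamics}\label{sec:existence}

We prove Lemma~\ref{lem:flow}; compare \cite{DGL}. First place the ball and a Poisson gas on a torus of side $\ell$. Fix the number of particles and the energy, and multiply the coordinates of the ball by $\sqrt M$. The system becomes a billiard in a compact domain with piecewise smooth boundary. For such a billiard, almost every orbit is defined for all times, with finitely many collisions in each bounded interval. Each collision is transversal and lies on one face, and the Liouville measure is preserved \cite[Chapter 6]{CFS}. So the state seen from the ball is stationary.

Follow a state freely until its next collision. This describes it by the waiting time $s$ and the collision data. Free motion preserves the Poisson intensity, and the flux through the sphere has Jacobian $w$. By Mecke's formula, the Gibbs measure in these coordinates is $ds\,d\nu$, restricted to values of $s$ smaller than the time since the previous collision. The flow is therefore a suspension with cross-section measure $\nu$, and \eqref{eq:palm} is the usual formula for the crossings of a cross-section.

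Now fix $t_1$, and take the gas on the torus to be the restriction of $\eta$ to the cube $[-\ell/2,\ell/2]^d$. With probability tending to one as $\ell\to\infty$, the following hold for $|t|\leq t_1$.
\begin{itemize}
\item The ball stays within $\sqrt\ell$ of the origin. This follows from stationarity.
\item No particle on the torus has speed above $\sqrt\ell$. This follows from \eqref{eq:palm} and the Gaussian tails.
\item No particle of $\eta$ from outside the cube comes within $\ell/4$ of the origin.
\end{itemize}
On this event the motion on the torus gives a solution of the infinite system, and the two agree within distance $\ell/4$ of the origin. The solution is unique, by induction over its collisions. Stationarity passes to the limit, and reversibility is clear from \eqref{eq:rule}. The argument of the previous paragraph then gives \eqref{eq:palm} for the infinite system. \qed

\begin{thebibliography}{99}

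\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.

\bibitem{BGS1} T. Bodineau, I. Gallagher and L. Saint-Raymond, \emph{The Brownian motion as the limit of a deterministic system of hard-spheres}, Invent. Math. 203 (2016).

\bibitem{BGS2} T. Bodineau, I. Gallagher and L. Saint-Raymond, \emph{Derivation of an Ornstein--Uhlenbeck process for a massive particle in a rarified gas of particles}, Ann. Henri Poincar\'e 19 (2018).

\bibitem{BL} T. Bodineau and P. Le Bris, \emph{Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas}, arXiv:2602.16440.

\bibitem{BoS} C. Boldrighini and M. Soloveitchik, \emph{Drift and diffusion for a mechanical system}, Probab. Theory Related Fields 103 (1995).

\bibitem{BuS} L. A. Bunimovich and Ya. G. Sinai, \emph{Statistical properties of Lorentz gas with periodic configuration of scatterers}, Comm. Math. Phys. 78 (1981).

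\bibitem{CFS} I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai, \emph{Ergodic Theory}, Springer, 1982.

\bibitem{Dav} Yu. A. Davydov, \emph{Convergence of distributions generated by stationary stochastic processes}, Theory Probab. Appl. 13 (1968).

\bibitem{DK} W. De Roeck and A. Kupiainen, \emph{Diffusion for a quantum particle coupled to phonons in $d\geq3$}, Comm. Math. Phys. 323 (2013).

\bibitem{DGL} D. D\"urr, S. Goldstein and J. L. Lebowitz, \emph{A mechanical model of Brownian motion}, Comm. Math. Phys. 78 (1981).

\bibitem{Ein} A. Einstein, \emph{\"Uber die von der molekularkinetischen Theorie der W\"arme geforderte Bewegung von in ruhenden Fl\"ussigkeiten suspendierten Teilchen}, Ann. Phys. 17 (1905).

\bibitem{Eps} P. S. Epstein, \emph{On the resistance experienced by spheres in their motion through gases}, Phys. Rev. 23 (1924).

\bibitem{ESY} L. Erd\H os, M. Salmhofer and H.-T. Yau, \emph{Quantum diffusion of the random Schr\"odinger evolution in the scaling limit}, Acta Math. 200 (2008).

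\bibitem{ET} L. Erd\H os and D. Q. Tuyen, \emph{Ergodic properties of the multidimensional Rayleigh gas with a semipermeable barrier}, J. Stat. Phys. 59 (1990).

\bibitem{Han} E. J. Hannan, \emph{Central limit theorems for time series regression}, Z. Wahrsch. Verw. Gebiete 26 (1973).

\bibitem{Har} T. E. Harris, \emph{Diffusion with ``collisions'' between particles}, J. Appl. Probab. 2 (1965).

\bibitem{Her} F. Hern\'andez, \emph{Quantum diffusion via an approximate semigroup property}, arXiv:2206.12998.

\bibitem{Hol} R. Holley, \emph{The motion of a heavy particle in an infinite one dimensional gas of hard spheres}, Z. Wahrsch. Verw. Gebiete 17 (1971).

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{LT} C. Lutsko and B. T\'oth, \emph{Invariance principle for the random Lorentz gas: beyond the Boltzmann--Grad limit}, Comm. Math. Phys. 379 (2020).

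\bibitem{LZ} T. J. Lyons and W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).

\bibitem{OAI} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, 2026.

\bibitem{Pis} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. 1206, Springer, 1986.

\bibitem{SS} Ya. G. Sinai and M. R. Soloveichik, \emph{One-dimensional classical massive particle in the ideal gas}, Comm. Math. Phys. 104 (1986).

\bibitem{Spi} F. Spitzer, \emph{Uniform motion with elastic collision of an infinite particle system}, J. Math. Mech. 18 (1969).

\bibitem{Spo} H. Spohn, \emph{Large Scale Dynamics of Interacting Particles}, Springer, 1991.

\bibitem{ST} D. Sz\'asz and B. T\'oth, \emph{Bounds for the limiting variance of the ``heavy particle'' in $\R^1$}, Comm. Math. Phys. 104 (1986).

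\bibitem{Zuy} S. Zuyev, \emph{Stopping sets: gamma-type results and hitting properties}, Adv. in Appl. Probab. 31 (1999).

\end{thebibliography}

\end{document}
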